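\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{A Lower Bound of $\exp\bigl((\log n)^{\Omega(1/\log\log\log n)}\bigr)$\\ for Dimension Reduction in $\ell_p$, $1<p<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D_p(n,K)$ denote the least $N$ such that every $n$-point subset of $\ell_p$ embeds into $\ell_p^N$ with distortion at most $K$, by a map that need not be linear. We prove that for each fixed $1<p<2$ there is $c_p>0$ such that, for all large $n$,
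\[
D_p(n,K)\geq \exp\left((\log n)^{c_p/\log\log\log n}\right)
\qquad\text{whenever}\qquad K\leq(\log n)^{c_p/\log\log\log n}.
\]
In particular, no dimension that is quasi-polynomial in $\log n$ suffices for constant distortion. The hard set is a net in a union of low-dimensional subspaces. Each of them has a short $\ell_p$-subspace embedding, but these embeddings cannot be made to agree on the intersections. The method also shows that an embedding of a single $d$-dimensional subspace may need $\exp(d^{(2-p)/200})$ rows if its norm on the ambient space is bounded.
\end{abstract}

\section{Introduction}

Dimension reduction in $\ell_p$ has a linear form, in which a subspace is to be preserved, and a metric form, in which a finite set is. For $1\leq p<2$ the linear form is now well understood. Every $d$-dimensional subspace of $\ell_p$ embeds into $\ell_p^N$ with distortion $1+\eps$ and $N\lesssim_p d/\eps^2$, by results of Reis and Rothvoss~\cite{RR} and of Dai and Kosov~\cite{DK}. Li~\cite{Li} proved that this is optimal up to logarithmic factors when $d\gtrsim\log(1/\eps)$. This paper concerns the metric form, which goes back to Johnson and Lindenstrauss~\cite{JL}.

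\begin{definition}[Dimension reduction in $\ell_p$]
For $n\geq2$ and $p,K\geq1$, let $D_p(n,K)$ be the least $N$ such that every set $\cN$ of $n$ points in $\ell_p$ admits a map $F:\cN\to\ell_p^N$ with
\[
\norm{x-y}_p\leq\norm{F(x)-F(y)}_p\leq K\norm{x-y}_p,\qquad\forall x,y\in\cN.
\]
\end{definition}

We refer to~\cite{Naor} for a survey. For fixed $K>1$ we have $D_2(n,K)\asymp\log n$~\cite{JL}, whereas $D_1(n,K)\geq n^{\Omega(1/K^2)}$~\cite{BC}. For every $p$ one has $D_p(n,1)\leq\binom n2$~\cite{Ball}, and a recent preprint~\cite{OpenAI} gives $D_p(n,K)\leq n^{o(1)}$ for fixed $1<p<\infty$ and $K>1$. Naor and Ren~\cite{NR} study obstructions to dimension reduction that come from Euclidean snowflakes. For $1<p<2$, Lee, Mendel and Naor~\cite{LMN} showed that \emph{linear} maps need polynomially many dimensions. For general maps in this range, we know of no published lower bound for constant distortion whose order exceeds the volume bound $\log n$. A net of a single subspace cannot do better, because of the upper bounds for the linear form.

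Our main result is the following.

\begin{theorem}\label{thm:main}
Let $1<p<2$ be a constant. There is $c_p>0$ such that, for all sufficiently large $n$,
\[
D_p(n,\kappa)\geq e^{\kappa},\qquad\text{where}\qquad\kappa=(\log n)^{c_p/\log\log\log n}.
\]
\end{theorem}

We deduce it from a statement about families of subspace embeddings. Give $G=\F_2^M$ the uniform probability measure $\mu$, so that the real space $L_p(G)$ is isometric to $\ell_p^{2^M}$. A \emph{node of depth $r$} is a subcube $C\subseteq G$ obtained by fixing the first $r$ coordinates. The nodes form a binary tree whose root is $G$ and whose leaves are the points of $G$.

\begin{definition}[Compatible system]
Suppose that a subspace $X_C\subseteq L_p(G)$ is given for every node $C$. Linear maps $\Phi_C:X_C\to\ell_p^N$ form a \emph{compatible system} if $\norm{\Phi_C}\leq M$ for all $C$ and, whenever $C'$ is a child of $C$,
\[
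\norm{\Phi_Cx-\Phi_{C'}x}_p\leq\frac{\norm{x}_p}{4M},\qquad\forall x\in X_C\cap X_{C'}.
\]
\end{definition}

\begin{theorem}\label{thm:tree}
Let $1<p<2$ be a constant, let $t$ be a sufficiently large power of two, and let $M=2^t$. There are subspaces $X_C$ of dimension $2^{O_p(t\log t)}$ and a random unit vector $\chi\in X_G$ such that every compatible system with $\E\norm{\Phi_G\chi}_p\geq1$ has $N\geq2^{M/2}$.
\end{theorem}

The method also applies to one subspace, provided that the embedding does not expand the vectors outside it by much.

\begin{theorem}\label{thm:bounded}
Let $1<p<2$ and $K\geq1$ be constants. For all sufficiently large $d$ there is a real matrix $A$ with $d$ columns and the following property. If a matrix $\Phi$ with $N$ rows satisfies $\norm{\Phi Ax}_p\geq\norm{Ax}_p$ for all $x$ and $\norm{\Phi}_{p\to p}\leq K$, then
\[
N\geq\exp\left(d^{(2-p)/200}\right).
\]
\end{theorem}

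Exponential bounds of a related kind in $L_1$ are due to Figiel, Johnson and Schechtman~\cite{FJS}. For $1<p<\infty$ with $p\neq2$, Bourgain~\cite{B92} used spans of Walsh functions to show that a bounded operator on $L_p$ that fixes a $d$-dimensional subspace pointwise may need rank superpolynomial in $d$. Theorem~\ref{thm:bounded} asks less of the operator and gives a larger bound.

We do not determine the order of $D_p(n,K)$. In particular, we do not know whether the factor $\log\log\log n$ can be removed, and our argument does not cover $p>2$.

\subsection{Review of the linear obstruction}

We first recall why linear maps fail, in a version of the argument of~\cite{LMN}. For $\xi$ in the dual space $G^*$, let $\chi_\xi(g)=(-1)^{\xi(g)}$ be the corresponding Walsh function. Squares of vectors are taken coordinatewise. For $v\in\R^N$, put
\[
\sigma(v)=\sum_{\omega=1}^N|v_\omega|^{p/2}.
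\]
Since $p<2$, the function $\sigma$ is subadditive. Suppose that vectors $v_g\in\R^N$, indexed by $g\in G$, satisfy $\norm{v_g}_p\leq K|G|^{-1/p}$. H\"older's inequality and $\norm{v_g}_2\leq\norm{v_g}_p$ give
\begin{equation}\label{eqn:holder}
\sigma\Bigl(\sum_{g}v_g^2\Bigr)\leq N^{1-p/2}\Bigl(\sum_g\norm{v_g}_2^2\Bigr)^{p/2}\leq K^p\left(\frac{N}{|G|}\right)^{1-p/2}.
\end{equation}
Now let $\Phi:L_p(G)\to\ell_p^N$ have norm at most $K$, and take $v_g=\Phi\one_{\{g\}}$. By Parseval's identity, $\sum_gv_g^2=\E_\xi(\Phi\chi_\xi)^2$. If $\norm{\Phi\chi_\xi}_p\geq1$ for all $\xi$, then the left side of \eqref{eqn:holder} is at least $1$, and $N\gtrsim_{p,K}|G|$.

A nonlinear map can be linearized by smoothing, but doing so on all of $L_p(G)$ takes a net with exponentially many points in $|G|$. This brings us back to $N\gtrsim\log n$.

\subsection{Our modification}

Inequality \eqref{eqn:holder} does not require the vectors $v_g$ to come from one linear map. We let them come from the leaves of a compatible system, and we replace Parseval's identity by $M$ approximate identities, one for each level of the tree. Each involves only a small subspace.

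A subspace $U\subseteq G^*$ partitions $G$ into \emph{cells}, the maximal sets on which all functionals in $U$ are constant. To $U$ we associate the sum of $(\Phi\one_P)^2$ over its cells $P$. Our analytic lemma says that this sum hardly changes when a map $\psi$ is adjoined to $U$, provided that $U$ already contains several random shifts $\phi_i+\nu_i\psi$. The lemma uses $p<2$. It places no restriction on the rest of $U$, which may depend on the $\nu_i$.

Next we construct a random subspace $H\subseteq G^*$ from $O(\log M\log\log M)$ random bits. Every coordinate of $G$ can be adjoined to $H$ by a chain of such steps and their reverses, and the dimension stays $O(\log M\log\log M)$ throughout. Thus the chain for the next coordinate fits into one subspace $X_C$ of dimension $M^{O(\log\log M)}$. Having adjoined that coordinate, we split $C$ into its two children and start again from $H$. Finally, smoothing a nonlinear embedding at a smaller scale for each level of the tree produces a compatible system.

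Several ingredients come from elsewhere. Comparing averages along a chain of sets of characters recalls Davie's work on the approximation problem~\cite{Davie}. The subspace $H$ is built from derivatives of polynomials, as in the method of multiplicities~\cite{DKSS} and in multiplicity codes~\cite{KSY}. The dimension is kept small by running computations backwards, as in Bennett's reversible computation~\cite{Bennett}. The smoothing follows the idea of Bourgain's discretization theorem~\cite{B87,GNS}.

\section{Hard Instance}

Fix $1<p<2$ and set $\gamma=(2-p)/6$. All linear maps defined on $G$ are $\F_2$-linear, and $q$ always denotes a power of two. For a linear map $\psi$ on $G$, let $[\psi]\subseteq G^*$ be the space of functionals that factor through $\psi$. All random subspaces and maps in this section are functions of one \emph{seed}, which is uniformly distributed on a finite set.

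For a set $C\subseteq G$, a subspace $U\subseteq G^*$, and a linear map $\Phi$ from a subspace of $L_p(G)$ to $\ell_p^N$, write
\[
Q(\Phi,C,U)=\sum_{P\text{ a cell of }U}(\Phi\one_{C\cap P})^2\in\R^N
\]
whenever the terms are defined. By orthogonality of characters, $Q(\Phi,G,U)=\E_{\xi\in U}(\Phi\chi_\xi)^2$. Concavity then gives
\begin{equation}\label{eqn:parseval}
\sigma\bigl(Q(\Phi,G,U)\bigr)\geq\E_{\xi\in U}\norm{\Phi\chi_\xi}_p^p.
\end{equation}

\begin{definition}[Step]
Random subspaces $U\subseteq U'$ of $G^*$ form a \emph{$(q,m)$-step} if there are random linear maps $\psi,\phi_1,\dots,\phi_m:G\to\F_q$ and a uniform vector $\nu\in\F_q^m$, independent of $(\psi,\phi_1,\dots,\phi_m)$, such that
\[
[\phi_i+\nu_i\psi]\subseteq U\quad(1\leq i\leq m),\qquad U'=U+[\psi].
\]
The \emph{cost} of the step is $3q^{1-\gamma m}$.
\end{definition}

\begin{lemma}\label{lem:step}
Let $U\subseteq U'$ be a step of cost $\eps$, and let $C\subseteq G$. Let $X\subseteq L_p(G)$ be a subspace that contains $\one_{C\cap P}$ for every cell $P$ of every value of $U'$. Then every linear map $\Phi:X\to\ell_p^N$ satisfies
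\[
\E\,\sigma\bigl(Q(\Phi,C,U)-Q(\Phi,C,U')\bigr)\leq\eps\norm{\Phi}^p\mu(C).
\]
\end{lemma}

Now let $M=2^t$ and $G=\F_2^M$. A \emph{chain} of length $T$ is a sequence of random subspaces $U_0,\dots,U_T$ in which any two consecutive members are equal or form, in one of the two orders, a step of cost at most $3M^{-12}$. Chains can be reversed and concatenated. Adding the same random subspace to every member of a chain gives another chain, \emph{whatever its dependence on the seed}. This is immediate from the definition of a step.

\begin{lemma}\label{lem:chain}
Let $t$ be a sufficiently large power of two. There is a random subspace $H\subseteq G^*$, with a seed of $O_p(t\log t)$ bits, that has the following property. For each coordinate functional $g_r$, $1\leq r\leq M$, there is a chain from $H$ to $H+[g_r]$ of length at most $M^6$ whose members have dimension $O_p(t\log t)$.
\end{lemma}

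We can now define the hard instance. For a node $C$ of depth $r<M$, let $X_C$ be the span of the functions $\one_{C\cap P}$, where $P$ ranges over the cells of all members of the chain for $g_{r+1}$, for all values of the seed. For a leaf, let $X_C=\R\one_C$. Lemma~\ref{lem:chain} gives
\begin{equation}\label{eqn:dimension}
\dim X_C\leq2^{O_p(t\log t)}.
\end{equation}
Let $\chi=\chi_\xi$, where we first draw $H$ and then draw $\xi$ uniformly from $H$. This is a unit vector in $X_G$.

\subsection{Analysis of One Step}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Condition on the map $\pi=(\phi_1,\dots,\phi_m,\psi):G\to B$, where $B=\F_q^{m+1}$. All expectations in this proof are conditional ones. The random line
\[
V=\{(-\nu_1c,\dots,-\nu_mc,c):c\in\F_q\}\subseteq B
\]
has $q$ elements, and each nonzero element of $B$ lies in it with probability at most $q^{-m}$. The map $\pi$ sends each cell $P$ of $U$ into a coset of $V$. The cells of $U'$ are the nonempty sets $P\cap\pi^{-1}(\beta)$ with $\beta\in B$.

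Fix a coordinate $\omega\in[N]$ and put
\[
y_{P,\beta}=(\Phi\one_{C\cap P\cap\pi^{-1}(\beta)})_\omega,\qquad
A_\beta=\Bigl(\sum_Py_{P,\beta}^2\Bigr)^{1/2},\qquad
a_\beta=(\E A_\beta^2)^{1/2}.
\]
The $\omega$-th coordinate of $Q(\Phi,C,U)-Q(\Phi,C,U')$ equals $\sum_P\sum_{\beta\neq\beta'}y_{P,\beta}y_{P,\beta'}$. Only pairs with $\beta-\beta'\in V$ contribute. By Cauchy--Schwarz, its absolute value is at most $\cB(A,A)$, where
\[
\cB(x,y)=\sum_{\beta-\beta'\in V\setminus\{0\}}x_\beta y_{\beta'}.
\]

We first bound $a$. For $x_1,\dots,x_k\in X$, the Marcinkiewicz--Zygmund inequality states that
\[
\Bigl\|\Bigl(\sum_i(\Phi x_i)^2\Bigr)^{1/2}\Bigr\|_p\leq\norm\Phi\Bigl\|\Bigl(\sum_ix_i^2\Bigr)^{1/2}\Bigr\|_p.
\]
It follows by applying $\Phi$ to a combination of the $x_i$ with independent Gaussian coefficients and taking $p$-th moments. Fix $\beta$, and take for the $x_i$ the functions $\one_{C\cap P\cap\pi^{-1}(\beta)}$, over all $P$ and all seeds, each multiplied by the square root of the conditional probability of its seed. Their squares sum to $\one_{C\cap\pi^{-1}(\beta)}$. Summing the $p$-th powers of the resulting inequalities over $\beta$, we obtain
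\[
\sum_{\omega=1}^N\norm{a(\omega)}_p^p\leq\norm\Phi^p\mu(C).
\]
It therefore suffices to show, for each fixed $\omega$, that
\begin{equation}\label{eqn:pointwise}
\E\,\cB(A,A)^{p/2}\leq3q^{p-1-\gamma m}\norm a_p^p.
\end{equation}

We use the Riesz--Thorin theorem in the following form. If a bilinear form is bounded by $b_1$ on complex $\ell_1\times\ell_1$ and by $b_2$ on complex $\ell_2\times\ell_2$, then the $(p/2)$-th power of its norm on $\ell_p\times\ell_p$ is at most $b_1^{1-p/2}b_2^{p-1}$.

Let $R=q^{m/3}$. Write $A=A'+A''$, where $A'_\beta=A_\beta$ if $A_\beta\leq Ra_\beta$ and $A'_\beta=0$ otherwise. Since $\cB$ is symmetric with nonnegative coefficients,
\[
\cB(A,A)\leq\cB(A',A')+2\cB(A'',A).
\]
We have $\E A_\beta^p\leq a_\beta^p$ and $\E(A''_\beta)^p\leq R^{p-2}a_\beta^p$. For $\cB$ we can take $b_1=1$ and $b_2=q$. Hence
\begin{equation}\label{eqn:large}
\E\,\cB(A'',A)^{p/2}\leq q^{p-1}\bigl(\E\norm{A''}_p^p\bigr)^{1/2}\bigl(\E\norm{A}_p^p\bigr)^{1/2}\leq q^{p-1-\gamma m}\norm a_p^p.
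\end{equation}

For the other term, let $u_\beta=A'_\beta/a_\beta$, with $u_\beta=0$ if $a_\beta=0$. Then $0\leq u_\beta\leq R$ and $\E u_\beta^2\leq1$. Consider the deterministic form $\widetilde\cB(x,y)=\E\,\cB(ux,uy)$, with products taken coordinatewise. Its coefficients are at most $R^2q^{-m}=q^{-m/3}$, and
\[
|\widetilde\cB(x,y)|\leq q\,\E\bigl[\norm{ux}_2\norm{uy}_2\bigr]\leq q\norm x_2\norm y_2.
\]
So for this form we can take $b_1=q^{-m/3}$ and $b_2=q$. By Jensen's inequality,
\begin{equation}\label{eqn:small}
\E\,\cB(A',A')^{p/2}\leq\widetilde\cB(a,a)^{p/2}\leq q^{p-1-\gamma m}\norm a_p^p.
\end{equation}
Inequalities \eqref{eqn:large} and \eqref{eqn:small} imply \eqref{eqn:pointwise}.
\end{proof}

\subsection{The Random Subspace}\label{sec:hash}

The construction has as parameters two powers of two $t>t_*\geq16$ and field sizes $q_0\leq\dots\leq q_J$, where $t/2^J=t_*$. Put
\[
t_j=t/2^j,\qquad n_j=2^{t_j}\log_2q_j\qquad(0\leq j\leq J).
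\]
The seed consists of independent uniform points $\lambda^j\in\F_{q_j}^{t_j}$ for $0\leq j<J$.

Identify $\F_2^{n_j}$ with the space of multilinear polynomials in $t_j$ variables over $\F_{q_j}$. A linear map $y:G\to\F_2^{n_j}$ is then a polynomial $f$ whose coefficients are linear maps on $G$. For $I\subseteq[t_j]$, let $\partial_If$ be its formal derivative in the variables indexed by $I$. For each point $\nu$, the value $\partial_If(\nu)$ is a linear map $G\to\F_{q_j}$. Define
\[
\cJ_\nu y=\bigl(\partial_If(\nu)\bigr)_{|I|<t_j/16}.
\]
There are at most $(16e)^{t_j/16}\leq2^{t_j/2}$ entries. After padding with zeros, we may therefore regard $\cJ_\nu y$ as a linear map $G\to\F_2^{n_{j+1}}$. Define recursively
\[
H_J(y)=[y],\qquad H_j(y)=H_{j+1}(\cJ_{\lambda^j}y)\quad(j<J).
\]
Then $H_j(y)\subseteq[y]$ and $\dim H_j(y)\leq n_J$.

The following observation supplies all the steps that we need.

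\begin{lemma}\label{lem:derivative}
Let $\nu\in\F_{q_j}^{t_j}$ be uniform and independent of $y$, and let $I\subseteq[t_j]$ be nonempty. If a random subspace $U$ contains $[\partial_{I\setminus\{i\}}f(\nu)]$ for every $i\in I$, then $U\subseteq U+[\partial_If(\nu)]$ is a $(q_j,|I|)$-step.
\end{lemma}

\begin{proof}
Let $\psi=\partial_If(\nu)$. The polynomial $\partial_{I\setminus\{i\}}f$ is affine in the $i$-th variable and does not involve the other variables in $I$. Hence $\partial_{I\setminus\{i\}}f(\nu)=\phi_i+\nu_i\psi$, where $\phi_i$ and $\psi$ depend only on $f$ and on the coordinates of $\nu$ outside $I$.
\end{proof}

\subsection{Chains of Small Subspaces}

We now prove Lemma~\ref{lem:chain}. Let $t_*$ be the least power of two that is at least $32/\gamma$, and set
\[
\ell=12t_*t,\qquad q_j=2^{\ell/t_j},\qquad b=n_J=2^{t_*}\ell/t_*.
\]
Then $\ell\leq b=O_p(t)$, and the seed has $J\ell=O_p(t\log t)$ bits. The cost of a $(q_j,t_j/16)$-step is
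\begin{equation}\label{eqn:cost}
3\cdot2^{\ell/t_j-\gamma\ell/16}\leq3\cdot2^{-\gamma\ell/32}\leq3M^{-12},
\end{equation}
so such steps may be used in chains.

Call a random subspace a \emph{register} if its dimension is always at most $b$. A chain has \emph{size $(w,T)$} if its length is at most $T$ and its members always have dimension at most $wb$. We write $U\sim U'$ for a chain from $U$ to $U'$. We say that $U$ \emph{opens} $Y$ with size $(w,T)$ if, for every register $Z\subseteq Y$, there is a chain $U\sim U+Z$ of that size. Here $Z$ may be any function of the seed.

\begin{lemma}\label{lem:sum}
If there are chains $U\sim U+Y_i$ of size $(w,T)$ for $1\leq i\leq k$, then $U$ opens $Y_1+\dots+Y_k$ with size $(w+1,2kT)$.
\end{lemma}

\begin{proof}
Let $Z\subseteq Y_1+\dots+Y_k$ be a register. For each value of the seed, choose a basis $(z^a)_a$ of $Z$ and write $z^a=\sum_iz^a_i$ with $z_i^a\in Y_i$. Let $Z_i$ be the span of the partial sums $z_1^a+\dots+z_i^a$, as $a$ varies. Each $Z_i$ is a register, $Z_0=0$, $Z_k=Z$, and $Z_{i-1}+Y_i=Z_i+Y_i$. Run the $i$-th chain forwards with $Z_{i-1}$ added, and then backwards with $Z_i$ added. This gives
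\[
U+Z_{i-1}\sim U+Z_{i-1}+Y_i=U+Z_i+Y_i\sim U+Z_i.
\]
Concatenating these chains proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Set $w_J=T_J=1$, $w_j=w_{j+1}+5$ and $T_j=8^{t_j}T_{j+1}$. We prove the following claim by downward induction on $j$.

\medskip
\noindent\emph{Claim.} If a random linear map $y:G\to\F_2^{n_j}$ depends only on $\lambda^0,\dots,\lambda^{j-1}$, then $H_j(y)$ opens $[y]$ with size $(w_j,T_j)$.
\medskip

For $j=J$ there is nothing to prove, since $H_J(y)=[y]$. Let $j<J$. Abbreviate $s=t_j$, $m=s/16$, $w=w_{j+1}$ and $T=T_{j+1}$, and let $f$ be the polynomial associated with $y$. For $x\in\{0,1\}^s$, put
\[
\nu^x=\lambda^j+x,\qquad D_I^x=[\partial_If(\nu^x)],\qquad H^x=H_{j+1}(\cJ_{\nu^x}y).
\]
Each point $\nu^x$ is uniform and independent of $y$. Each $D_I^x$ and each $H^x$ is a register, and $H^0=H_j(y)$. By induction,
\begin{equation}\label{eqn:inner}
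H^x\text{ opens }\sum_{|I|<m}D_I^x\text{ with size }(w,T).
\end{equation}

\emph{One more derivative.} Let $|I|=m$ and $Z=\sum_{i\in I}D^x_{I\setminus\{i\}}$. This is a register, since its dimension is at most $m\log_2q_j=\ell/16$. Consider
\[
H^x\sim H^x+Z\sim H^x+Z+D_I^x\sim H^x+D_I^x.
\]
The first part comes from \eqref{eqn:inner}. The second is a single step, by Lemma~\ref{lem:derivative} and \eqref{eqn:cost}. The third is the reverse of the first, with $D_I^x$ added. The whole chain has size $(w+1,3T)$. For $|I|<m$, a chain $H^x\sim H^x+D_I^x$ is given directly by \eqref{eqn:inner}. By Lemma~\ref{lem:sum},
\begin{equation}\label{eqn:larger}
H^x\text{ opens }\sum_{|I|\leq m}D_I^x\text{ with size }(w+2,\,6\cdot2^sT).
\end{equation}

\emph{Moving the point.} Suppose that $x$ and $x'$ differ only in coordinate $i$. Then $\partial_If(\nu^{x'})$ equals $\partial_If(\nu^x)$ if $i\in I$, and equals $\partial_If(\nu^x)+\partial_{I\cup\{i\}}f(\nu^x)$ otherwise. Therefore
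\[
H^{x'}\subseteq\sum_{|I|<m}D_I^{x'}\subseteq\sum_{|I|\leq m}D_I^x,
\]
and the same holds with $x$ and $x'$ exchanged. Two applications of \eqref{eqn:larger} give $H^x\sim H^x+H^{x'}\sim H^{x'}$. Following a path in $\{0,1\}^s$, we obtain for every $x$ a chain
\begin{equation}\label{eqn:move}
H^0\sim H^x\quad\text{of size }(w+2,\,12s2^sT).
\end{equation}

\emph{Interpolation.} For every $x$, consider
\[
H^0\sim H^0+H^x\sim H^0+H^x+D^x_\emptyset\sim H^0+D^x_\emptyset.
\]
The first part is \eqref{eqn:move} with $H^0$ added. The second comes from \eqref{eqn:inner}, with $H^0$ added. The third is the reverse of \eqref{eqn:move}, with $H^0+D_\emptyset^x$ added. This chain has size $(w+4,25s2^sT)$. A multilinear polynomial is determined by its values on $\lambda^j+\{0,1\}^s$, so $[y]=\sum_xD_\emptyset^x$. By Lemma~\ref{lem:sum}, $H^0$ opens $[y]$ with size $(w+5,50s4^sT)$. Since $s\geq16$, we have $50s4^s\leq8^s$, and the claim follows.

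Finally, $n_0\geq M$. Let $y$ be the inclusion of $G$ in $\F_2^{n_0}$, so that $[y]=G^*$, and let $H=H_0(y)$. The claim, applied to the register $[g_r]$, gives a chain of length at most $T_0\leq8^{2t}=M^6$. Its members have dimension at most $(5J+1)b=O_p(t\log t)$.
\end{proof}

\section{Lower Bound for Compatible Systems}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Take the subspaces $X_C$ and the vector $\chi$ defined after Lemma~\ref{lem:chain}. Their dimensions are bounded in \eqref{eqn:dimension}. Let $(\Phi_C)$ be a compatible system with $\E\norm{\Phi_G\chi}_p\geq1$. For $0\leq r\leq M$, define $\Psi_r\geq0$ by
\[
\Psi_r^p=\E\,\sigma\Bigl(\sum_{C\text{ of depth }r}Q(\Phi_C,C,H)\Bigr).
\]
By \eqref{eqn:parseval} and Jensen's inequality, $\Psi_0\geq1$. We show that
\begin{equation}\label{eqn:round}
\Psi_{r+1}\geq\Psi_r-\frac1{2M},\qquad0\leq r<M.
\end{equation}

Define $\widetilde\Psi_r$ in the same way as $\Psi_r$, but with $H+[g_{r+1}]$ in place of $H$. For each node $C$ of depth $r$, apply Lemma~\ref{lem:step} to $\Phi_C$ and to every step in the chain from $H$ to $H+[g_{r+1}]$. The definition of $X_C$ ensures that the lemma applies. As $\sigma$ is subadditive and the measures of these nodes sum to one,
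\[
\Psi_r^p\leq\widetilde\Psi_r^p+M^6\cdot3M^{-12}\cdot M^p.
\]
Consequently, for large $M$,
\begin{equation}\label{eqn:refine}
\Psi_r\leq\widetilde\Psi_r+M(3M^{-6})^{1/2}\leq\widetilde\Psi_r+\frac1{4M}.
\end{equation}

The nonempty intersections of $C$ with the cells of $H+[g_{r+1}]$ are exactly the nonempty sets $C'\cap P$, where $C'$ is a child of $C$ and $P$ is a cell of $H$. Their indicators belong to both $X_C$ and $X_{C'}$. Thus $\widetilde\Psi_r$ and $\Psi_{r+1}$ are the norms of the two random arrays
\[
\bigl(\Phi_C\one_{C'\cap P}\bigr)_{C',P}\qquad\text{and}\qquad\bigl(\Phi_{C'}\one_{C'\cap P}\bigr)_{C',P},
\]
where we take the $\ell_2$ norm over $(C',P)$ and then the $L_p$ norm over the seed and the coordinate $\omega$. The triangle inequality, the subadditivity of $\sigma$ and compatibility give
\[
|\widetilde\Psi_r-\Psi_{r+1}|^p\leq\E\sum_{C',P}\norm{(\Phi_C-\Phi_{C'})\one_{C'\cap P}}_p^p\leq(4M)^{-p}\,\E\sum_{C',P}\mu(C'\cap P)=(4M)^{-p}.
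\]
Together with \eqref{eqn:refine}, this proves \eqref{eqn:round}.

It follows that $\Psi_M\geq1/2$. The nodes of depth $M$ are the points of $G$, so $\Psi_M^p=\sigma(\sum_gv_g^2)$ with $v_g=\Phi_{\{g\}}\one_{\{g\}}$. We have $\norm{v_g}_p\leq M|G|^{-1/p}$. By \eqref{eqn:holder},
\[
N\geq2^M(2M)^{-2p/(2-p)},
\]
which is at least $2^{M/2}$ when $t$ is large.
\end{proof}

\section{Dimension Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the subspaces from Theorem~\ref{thm:tree}, and let $d=\max_C\dim X_C$. Set
\[
L=M2^M,\qquad\theta=\frac1{100LdM},\qquad\delta=\theta^{2M+4}.
\]
For each $g\in G$, let $W_g$ be the sum of the subspaces $X_C$ over the $M+1$ nodes that contain $g$. Choose a $\delta$-net of the unit ball of $W_g$ with at most $(3/\delta)^{(M+1)d}$ points. Let $\cN\subseteq L_p(G)$ be the union of these $2^M$ nets. Since $\log(1/\delta)=O_p(M^2)$, there is a constant $a_p$ such that
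\begin{equation}\label{eqn:size}
\log|\cN|\leq O_p(M^3d)\leq2^{a_pt\log t}.
\end{equation}
Suppose that $F_0:\cN\to\ell_p^N$ is noncontracting and $K$-Lipschitz, with $K\leq M/4$. We show that $N\geq2^{M/2}$. We may assume that $N\leq2^M$.

\emph{Smoothing.} Extend each coordinate of $F_0$ to a $K$-Lipschitz real function on $L_p(G)$. The resulting map is $L$-Lipschitz. Convolve it with a smooth probability density supported in the ball of radius $\delta$. We obtain a smooth $L$-Lipschitz map $F:L_p(G)\to\ell_p^N$ that is within $L\delta$ of $F_0$ on $\cN$. By passing to nearby net points, we see that any $x,x'$ in the unit ball of the same $W_g$ satisfy
\begin{equation}\label{eqn:coarse}
\norm{x-x'}_p-6L\delta\leq\norm{F(x)-F(x')}_p\leq K\norm{x-x'}_p+6L\delta.
\end{equation}

For a node $C$ of depth $r$, let $Z_C$ be uniform on the ball of radius $\rho_r=\theta^{2r+2}$ in $X_C$. Take these vectors to be independent. For a point $z\in X_G$ with $\norm z_p\leq1/2$, to be chosen later, put
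\[
Y_C=z+\sum_{\text{nodes }C''\supseteq C}Z_{C''},\qquad\Phi_C^zv=\E\,\partial_vF(Y_C)\quad(v\in X_C),
\]
where $\partial_v$ is the directional derivative. Each $\Phi_C^z$ is linear. Whenever we use \eqref{eqn:coarse} below, the two points lie in a common $W_g$ and have norm at most $1/2+2\theta^2+\theta<1$.

We need one elementary fact. If $Z$ is uniform on a ball of radius $\rho$ in a normed space of dimension at most $d$, and $w$ is a vector in that space with $\norm w\leq\rho$, then
\begin{equation}\label{eqn:tv}
d_{\mathrm{TV}}(Z,Z+w)\leq1-\left(1-\norm w/\rho\right)^d\leq d\norm w/\rho.
\end{equation}
Indeed, both supports contain a common ball of radius $\rho-\norm w$.

\emph{Norms and compatibility.} Let $C$ have depth $r$, let $v\in X_C$ be a unit vector, and put $h=\theta\rho_r$. Let $Y$ be either $Y_C$ or $Y_{C'}$, where $C'$ is a child of $C$. In both cases $Y$ contains $Z_C$ as an independent summand. Write $F(Y+hv)-F(Y)=h\int_0^1\partial_vF(Y+shv)\,ds$. Since $\norm{\partial_vF}_p\leq L$, inequality \eqref{eqn:tv} gives
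\begin{equation}\label{eqn:quotient}
\norm{\E\,\partial_vF(Y)-\frac{\E[F(Y+hv)-F(Y)]}{h}}_p\leq2Ld\theta.
\end{equation}
Take $Y=Y_C$, and use \eqref{eqn:coarse} and $\delta\leq\theta h$. We obtain
\begin{equation}\label{eqn:upper}
\norm{\Phi_C^z}\leq K+8Ld\theta.
\end{equation}
Next suppose that $v\in X_C\cap X_{C'}$. We have $\norm{Y_{C'}-Y_C}_p\leq\rho_{r+1}=\theta h$, so the difference quotients in \eqref{eqn:quotient} for $Y_C$ and for $Y_{C'}$ differ by at most $2L\theta$. Hence
\begin{equation}\label{eqn:compatible}
\norm{\Phi_C^zv-\Phi_{C'}^zv}_p\leq6Ld\theta.
\end{equation}

\emph{The choice of $z$.} Let $\widetilde F(x)=\E F(x+Z_G)$. Then $\Phi_G^zv=\partial_v\widetilde F(z)$, and $\widetilde F$ is everywhere within $L\theta^2$ of $F$. For a unit vector $v\in X_G$, the lower bound in \eqref{eqn:coarse} gives
\[
\int_0^1\norm{\partial_v\widetilde F(z+s\theta v)}_p\,ds\geq\frac{\norm{\widetilde F(z+\theta v)-\widetilde F(z)}_p}{\theta}\geq1-8L\theta.
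\]
Average over $z$ in the ball of radius $1/2$ in $X_G$, and remove the shift $s\theta v$ by \eqref{eqn:tv}. This yields $\E_z\norm{\Phi_G^zv}_p\geq1-10Ld\theta\geq1/2$. Now take $v=\chi$ and average over $\chi$. There is a fixed $z$ for which $\E\norm{\Phi_G^z\chi}_p\geq1/2$.

By \eqref{eqn:upper}, \eqref{eqn:compatible} and the choice of $\theta$, the maps $\Phi_C=2\Phi_C^z$ form a compatible system. They satisfy $\E\norm{\Phi_G\chi}_p\geq1$, so Theorem~\ref{thm:tree} gives $N\geq2^{M/2}$.

Given a large $n$, let $t$ be the largest power of two with $2^{a_pt\log t}\leq\log n$. Then $t\gtrsim_p\log\log n/\log\log\log n$. By \eqref{eqn:size}, we can enlarge $\cN$ to a set of exactly $n$ points. Thus
\[
D_p(n,M/4)\geq2^{M/2}\geq e^{M/4},\qquad\text{and}\qquad M/4=2^{t-2}\geq(\log n)^{c_p/\log\log\log n}
\]
for a suitable $c_p>0$. This proves the theorem.
\end{proof}

\section{Subspace Embeddings of Bounded Norm}

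When one linear map is defined on all of $L_p(G)$, we need not keep the subspaces in a chain small, and we use each step only once. A field of constant size then suffices.

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Use the construction of Section~\ref{sec:hash} with all $q_j$ equal to $q=2^{\lceil42/(2-p)\rceil}$, so that $q^\gamma\geq128$. Choose a power of two $t_*\geq16$ with $12qK^p2^{-t_*/16}\leq1/2$. Let $G=\F_2^{n_0}$, which has $q^{2^t}$ elements. Let $y^0$ be the identity on $G$, and put $y^{j+1}=\cJ_{\lambda^j}y^j$ and $H=[y^J]$.

Let the columns of $A$ be the Walsh functions $\chi_\xi$ for which $\xi$ belongs to some value of $H$. There are fewer than $q^{2t}$ seeds, so there are at most $q^{2t+2^{t_*}}$ columns. Choose $t$ to be the largest power of two for which this bound is at most $d$, and append zero columns as needed. Since $\log_2q\leq43/(2-p)$, we have
\[
2^t\gtrsim_{p,K}d^{(2-p)/172}.
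\]
After rescaling, the given matrix is an operator $\Phi:L_p(G)\to\ell_p^N$ with $\norm\Phi\leq K$ and $\norm{\Phi\chi_\xi}_p\geq1$ for each of these Walsh functions. By \eqref{eqn:parseval}, $\E\,\sigma(Q(\Phi,G,H))\geq1$.

Let $f$ be the polynomial associated with $y^j$. Starting from $[y^{j+1}]$, adjoin the subspaces $[\partial_If(\lambda^j)]$ with $|I|\geq t_j/16$, in nondecreasing order of $|I|$. By Lemma~\ref{lem:derivative}, each addition is a $(q,|I|)$-step. We end at $[y^j]$, because the derivatives at one point determine $f$. For $m\geq t_j/16$ we have $\binom{t_j}m\leq(16e)^m\leq64^m$. Hence the total cost of passing from $H$ to $[y^0]=G^*$ is at most
\[
\sum_{j<J}\ \sum_{m\geq t_j/16}64^m\cdot3q\cdot128^{-m}\leq12q\,2^{-t_*/16}.
\]
Lemma~\ref{lem:step} now gives $\sigma(Q(\Phi,G,G^*))\geq1/2$. The cells of $G^*$ are the points of $G$, so \eqref{eqn:holder} yields
\[
N\geq q^{2^t}(2K^p)^{-2/(2-p)}\geq\exp\left(d^{(2-p)/200}\right)
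\]
for all sufficiently large $d$.
\end{proof}

\end{document}
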